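\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\Diff}{\operatorname{Diff}}

\begin{document}

\title{The homotopy type of spaces of $p$-convex domains
\footnotetext{Mathematics Subject Classification (2020): 53C42, 53C21, 57R65, 58D10.\\
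Keywords: $p$-convex; mean convex; $h$-principle; handle trading; spaces of metrics.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we prove a parametric $h$-principle for $p$-convexity. In any Riemannian $n$-manifold with $2p\ge n+3$, the space of strictly $p$-convex domains is weakly homotopy equivalent to the space of all compact domains $\Omega$ for which $(\Omega,\pa\Omega)$ is $(n-p)$-connected. This covers closed embedded mean convex hypersurfaces of $\R^n$, $n\ge5$, of every topological type. For every $p$, we show that the weak homotopy type is independent of the metric. As applications, the space of mean convex spheres is not contractible in high dimensions, while the space of metrics with positive Ricci curvature and mean convex boundary on a compact manifold of dimension at least five is empty or weakly contractible.
\end{abstract}

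\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Between convexity and mean convexity lies a scale of conditions on a hypersurface of an $n$-manifold: it is strictly $p$-convex if the sum of its $p$ smallest principal curvatures is positive. Sha (\cite{Sh1}) and Wu (\cite{W}) showed that a compact nonnegatively curved manifold with such a boundary has the homotopy type of a complex of dimension less than $p$. Harvey and Lawson (\cite{HL}) developed the associated theory of $p$-plurisubharmonic functions and solved its Levi problem. Ji, Liu and Yu (\cite{JLY}) added the $L^2$-method and derived vanishing and finiteness theorems for de Rham cohomology. For a compact domain $\Omega$ with a strictly $p$-plurisubharmonic defining function, the basic restriction is that $(\Omega,\pa\Omega)$ is $(n-p)$-connected. Conversely, Lawson and Michelsohn (\cite{LM}) proved that for $n\ge5$ a domain with $(\Omega,\pa\Omega)$ $1$-connected is isotopic to a mean convex one, and Sha (\cite{Sh2}) extended their handle attachment to all $p$.

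These theorems concern one domain at a time. Much less is known about the space of all $p$-convex domains. Using mean curvature flow with surgery, Buzano, Haslhofer and Hershkovits (\cite{BHH1}, \cite{BHH2}) found the path components of the spaces of $2$-convex spheres and tori in $\R^n$. Buzano and Maillot (\cite{BM}) treated mean convex spheres and Heegaard tori in three-manifolds of nonnegative Ricci curvature. On the intrinsic side, Ach\'e, Maximo and Wu (\cite{AMW}) studied metrics of nonnegative Ricci curvature with convex boundary on the three-ball. We know of no corresponding result for mean convex domains in higher dimensions, even for path components.

We show that, above the middle dimension, connectivity is the only restriction in families with any number of parameters. Our main result (Theorem \ref{main}) is the following: \emph{if $2p\ge n+3$, then in every Riemannian $n$-manifold the inclusion of the space of strictly $p$-convex domains into the space of all domains with $(\Omega,\pa\Omega)$ $(n-p)$-connected is a weak homotopy equivalence.} For $p=n-1$ the hypothesis reads $n\ge5$, and the theorem of Lawson and Michelsohn corresponds to surjectivity on $\pi_0$. We also prove an intrinsic version (Theorem \ref{metrics}): \emph{in the same range, the space of metrics of positive sectional curvature with strictly $p$-convex boundary on a given compact manifold is empty or weakly contractible.} The same is true for positive Ricci curvature with mean convex boundary.

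The proof has a geometric half and a topological half. The geometric half works for every $p$. It replaces $p$-convex domains by domains with a function subject to a condition at its critical points only, so the metric disappears from the problem. The thin necks that we use descend from \cite{LM} and \cite{Sh2}. The idea of shrinking along a fixed gradient field comes from the work of Cieliebak and Eliashberg on Stein manifolds (\cite{CE}). We record each shrinking by a single $p$-plurisubharmonic function. Such functions can be added, so no handle decomposition has to be followed in a family.

The topological half removes the unwanted critical points. It is a form of Smale's handle trading (see \cite{M}). Cerf (\cite{C}) and Hatcher and Wagoner (\cite{HW}) traded handles in one-parameter families. Hatcher (\cite{H}) and Igusa (\cite{I}) did so when the number of parameters is bounded in terms of the dimension. We need no such bound. We borrow two devices: solving the problem first along the walls of a fine subdivision, as in Thurston's work (\cite{Th}), and performing many disjoint surgeries weighted by a partition of unity, as in that of Galatius and Randal-Williams (\cite{GRW}).

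The plan of the paper is the following. Section 1 contains definitions and some facts about gradient flows. In section 2 we surround the skeleton of a gradient field by $p$-convex hypersurfaces, allowing degenerate critical points. Section 3 passes to families and completes the geometric half. Section 4 introduces two local constructions, which are used in section 5 to prove the trading theorem. The main results and their consequences are deduced in section 6.

\section{Preliminaries}

Throughout, $1\le p\le n-1$, and $(M,g)$ is a Riemannian $n$-manifold without boundary, not necessarily complete. The letter $N$ denotes a compact connected $n$-manifold with nonempty boundary, and $B^k$ is the closed unit ball. All spaces of maps carry the $C^\infty$ topology.

A \emph{domain} in $M$ is the image of an embedding of some $N$. The space $\mathcal D(M)$ of domains is the disjoint union of the spaces $\Emb(N,M)/\Diff(N)$. A family of domains over a ball can be parametrized by embeddings of a fixed $N$. A \emph{defining function} is negative in the interior and vanishes, with nonzero differential, on the boundary.

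\begin{definition}
A function $\varphi$ is \emph{$p$-plurisubharmonic} ($p$-psh) if $\tr_ED^2\varphi\ge0$ for every tangent $p$-plane $E$, and \emph{strictly $p$-psh} if these traces are positive. A domain is \emph{strictly $p$-convex} if it has a strictly $p$-psh defining function. Such domains form the space $\mathcal C_p(M,g)\subset\mathcal D(M)$.
\end{definition}

\begin{lemma}[\cite{Sh1}, \cite{W}]\label{wu}
A strictly $p$-convex domain has strictly $p$-convex boundary. The converse holds if the sectional curvature is nonnegative, or if $p=n-1$ and the Ricci curvature is nonnegative.
\end{lemma}

In those papers the function is obtained by smoothing a convex function of minus the distance to the boundary. For us, mean convex means strictly $(n-1)$-convex. We shall often use the formula
\begin{equation}\label{chain}
\tr_ED^2(\kappa\circ v)=\kappa'(v)\tr_ED^2v+\kappa''(v)\,\big|dv|_E\big|^2 .
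\end{equation}
Suppose that, on a compact set, $\tr_ED^2v>0$ whenever $dv|_E=0$. Then there is $L>0$ such that $\kappa\circ v$ is $p$-psh there whenever $\kappa''\ge L\kappa'\ge0$.

\begin{definition}
A defining function is \emph{$p$-admissible} if its Hessian has at least $n-p+1$ positive eigenvalues at each critical point. Such functions on $N$ form the space $\mathcal F_p(N)$. We write $\mathcal S_p(M)$ for the space of pairs $(\Omega,f)$ with $\Omega\in\mathcal D(M)$ and $f\in\mathcal F_p(\Omega)$.
\end{definition}

This definition involves no metric and allows degenerate critical points. Strictly $p$-psh defining functions are $p$-admissible.

Our parameter space is $\Lambda=B^k$, $k\ge0$, with $\pa\Lambda=\emptyset$ if $k=0$. All our spaces are defined by open conditions, so families may be assumed jointly smooth. Derivatives are taken along $N$ unless stated otherwise. Germs of infinite Milnor number have infinite codimension (Tougeron \cite{T}), so Thom's transversality theorem gives the following well-known fact.

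\begin{lemma}\label{generic}
Every smooth family of defining functions on $N$, parametrized by $\Lambda$, can be $C^\infty$-approximated by one whose members each have finitely many critical points.
\end{lemma}

\begin{remark}\label{isotopy}
Attach an outer collar to $N$. Let $u_{\la,s}$, $s\in[0,1]$, be a smooth family of functions which are positive outside $N$ and have $0$ as a regular value, with $\{u_{\la,0}\le0\}=N$. The flow of $-(\pa_su)\na u/|\na u|^2$, cut off away from $\{u=0\}$, gives diffeomorphisms $N\to\{u_{\la,s}\le0\}$. They fix every point at which $u$ is independent of $s$.
\end{remark}

For the rest of this section, $f$ is a defining function on $(N,g)$ with finitely many critical points, and $X=\na f$. The next condition is the gradient-like condition of \cite{CE}.

\begin{definition}
A smooth function $w$ on $N$ is \emph{adapted} to $f$ if, for some $\gamma>0$,
\begin{equation}\label{adapted}
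Xw\ge\gamma\,(|X|^2+|\na w|^2).
\end{equation}
\end{definition}

Away from the critical points of $f$ this only says $Xw>0$. Adapted functions form a convex cone containing $f$, and they have the same critical points as $f$. Expanding \eqref{adapted} at a critical point shows that $D^2w$ and $D^2f$ have the same kernel. This holds along the whole segment from $f$ to $w$, so they also have the same signature. Since $Xw$ is bounded below on a small shell around a critical point $x$, we have:
\begin{itemize}
\item[$(*)$] For each neighborhood $O$ of $x$ there is $\gamma'>0$ such that $w$ changes by at least $\gamma'$ along every orbit segment joining a point outside $O$ to a point sufficiently near $x$.
\end{itemize}

Let $S(x)$ be the set of points whose forward orbit converges to $x$. Number the critical points so that $f(x_1)\le f(x_2)\le\cdots$, and put $T_j=S(x_1)\cup\dots\cup S(x_j)$. The union $T$ of all the $S(x_j)$ is the \emph{skeleton}. It consists of the points whose forward orbit never reaches $\pa N$, so it is compact.

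Let $d(x)$ be the number of nonpositive eigenvalues of $D^2f(x)$. The center-stable manifold theorem (\cite{K}, \cite{HPS}) gives a neighborhood $O$ of $x$ and a $C^5$ disc $W_0$ of dimension $d(x)$, properly embedded in $O$. This disc is tangent to $X$ and contains every forward orbit that stays in $O$. Its normal space at $x$ is the positive eigenspace of $D^2f(x)$.

\begin{lemma}\label{stable}
(i) Each compact subset of $S(x)$ lies in a $C^5$ submanifold of dimension $d(x)$, and $S(x)$ lies in a countable union of such submanifolds.\\
(ii) Each $T_j$ is compact.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{stable}]
By $(*)$, $S(x)\cap\{f>b\}\subset W_0$ for $b<f(x)$ close to $f(x)$. The flow carries any compact subset of $S(x)$ into this set in finite time, which gives (i). A limit of points of $S(x_j)$ lies in $T$, hence in some $S(x_i)$. If $i\ne j$, then $(*)$ gives $f(x_i)<f(x_j)$. This proves (ii).
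\end{proof}

At a degenerate point $S(x)$ need not be a manifold. The next lemma encloses it in an invariant manifold without lateral boundary.

\begin{lemma}\label{close}
Let $w$ be adapted, let $x$ be a critical point with $d(x)<n$, and let $a<c=w(x)$. Assume that $S(x)\cap\{w\ge a\}$ is compact, and let $U$ be an open neighborhood of this set. For small $\delta>0$ there is a $d(x)$-dimensional $C^5$ submanifold $W\subset U$ which is closed in $\{a<w<c+\delta\}$ and tangent to $X$. It contains $S(x)\cap\{w>a\}$, agrees with $W_0$ near $x$, and contains no other critical point.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{close}]
We may assume that $\overline U$ misses $\pa N$ and the other critical points. Take a compact neighborhood $O_1\subset U\cap O$ of $x$, and $b\in(a,c)$ with $S(x)\cap\{w\ge b\}\subset\Int O_1$. The compact set $S_b=S(x)\cap\{w=b\}$ lies in the manifold $L_0=W_0\cap\{w=b\}$, whose normal bundle in $\{w=b\}$ is trivial and of positive rank.

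Thicken a compact neighborhood of $S_b$ in $L_0$ in one normal direction, take the boundary, and round its corners. This gives a closed manifold $L_1\subset\{w=b\}$, as close to $S_b$ as we wish, which agrees with $L_0$ near $S_b$. It is empty if $S_b$ is empty. If $L_1$ is close enough to $S_b$, its orbits descend to the level $a$ in bounded time inside $U$. For small $\delta$, they also stay in $O_1$ while $b\le w\le c+\delta$, by $(*)$.

Suppose that $y_\nu\to x$ and that the backward orbit of $y_\nu$ first meets $\pa O_1\cup\{w=b\}$ at $z_\nu$. Any limit of the $z_\nu$ has its forward orbit in $O_1$. It therefore lies in $S(x)$, hence in $S_b$. So $x$ has an open neighborhood $O_2\subset\{w>b\}$ from which every backward orbit, moving inside $O_1$, either tends to $x$ or reaches the level $b$ in the region where $L_1$ and $L_0$ agree.

Let $Y$ be the set of points of $\{w<c+\delta\}$ whose backward orbit tends to $x$. By $(*)$, $Y\subset O_2$ for small $\delta$. Define $W$ as the union of $W_0\cap Y$ with the set of points of $\{a<w<c+\delta\}$ on orbits through $L_1$. Then $W$ agrees with $W_0$ in $O_2\cap\{w<c+\delta\}$. If a point of $\overline W\cap\{a<w<c+\delta\}$ is not in $Y$, its orbit crosses the level $b$. Near such a point $W$ is the preimage of $L_1$ under projection along orbits, which is a submersion. The lemma follows.
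\end{proof}

\section{A Lawson--Michelsohn type surrounding theorem}

In this section $f\in\mathcal F_p(N)$ has finitely many critical points, so $d(x)\le p-1$ at each of them. We first create a pole along $W$ while keeping the level sets $p$-convex. Note that $W$ need not be orthogonal to the level sets of $w$.

\begin{lemma}\label{pole}
In the situation of Lemma \ref{close}, assume that $w$ is strictly $p$-psh on $\overline U$. Let $R=\{a'\le w\le c'\}$, where $a<a'<c<c'<c+\delta$. There is a $C^3$ function $v\le w$ on $R\setminus W$ such that:\\
(i) $v\to-\infty$ along $W$, and $v=w$ outside an arbitrarily thin tube around $W$;\\
(ii) $Xv>0$ away from the critical points of $f$;\\
(iii) in $U$, $\tr_ED^2v>0$ for every $p$-plane $E$ with $dv|_E=0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{pole}]
Let $r$ be the distance to $W$. We work in a thin tube $R\cap\{r\le r_0\}\subset U$. Extend $TW$ to a plane field $\Pi$ by parallel transport along normal geodesics, and put $\Theta=(\Pi\oplus\R\na r)^\perp$. Write $P_\Pi$, $P_\Theta$ for the orthogonal projections. Then $rD^2r=P_\Theta+O(r)$. There are constants $c_0,C_0>0$, independent of small $r_0$, such that
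\begin{equation}\label{angle}
\tr_ED^2w\ge c_0,\qquad |\na w|\le C_0\,(|P_\Pi\na w|+r).
\end{equation}
The second inequality holds on $W$ by \eqref{adapted}, because $X$ is tangent to $W$. It extends to the tube by Lipschitz continuity.

Let $\chi$ be a cut-off function equal to $1$ on $[0,r_0/2]$ and supported in $[0,r_0)$. Set
\[
v=w+\psi(r),\qquad \psi(r)=-\int_r^{\infty}\chi(s)\,(\ve s^{-\theta}+\ve's^{-1})\,ds .
\]
We choose first $\theta$ and $r_0$, then $\ve$, and finally $\ve'$, all positive and small. Property (i) is clear. Where $r\ge r_0/2$, the function $v-w$ is $C^2$-small, so (ii) and (iii) hold there. From now on let $r\le r_0/2$.

The quantity $Xr$ is the integral of $D^2f(\na r,\na r)$ along the normal geodesic from $W$. Hence $Xr\ge0$ near $x$, and $|Xr|\le Cr$ throughout the tube. Outside that neighborhood of $x$, $Xw$ has a positive lower bound, whereas $\psi'|Xr|\le C(\ve+\ve')$. This proves (ii).

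Let $dv|_E=0$, and put $\tau=\tr_EP_\Theta\ge0$. Then
\begin{equation}\label{trace}
\tr_ED^2v\ge c_0+\frac{\psi'}{r}(\tau-Cr)+\psi''\big|dr|_E\big|^2 .
\end{equation}
By (ii), $\nu=\na v/|\na v|$ is defined. Since $\dim(E\oplus\R\nu)=p+1$ and $\dim\Theta^\perp\le p$, we have
\begin{equation}\label{tau}
\tau\ge|P_{\Theta^\perp}\nu|^2,\qquad \big|dr|_E\big|^2\le1-\langle\nu,\na r\rangle^2 .
\end{equation}
Put $C_1=3\max|\na w|$. We always have $\psi''\ge-\psi'/r$. Where $\psi'<C_1$ we have $r>(\ve/C_1)^{1/\theta}$. For small $\ve'$, the stronger bound $\psi''\ge-2\theta\psi'/r$ therefore holds there.

\emph{Case 1: $\psi'\ge C_1$.} Then $\langle\nu,\na r\rangle^2\ge3/4$. By \eqref{tau}, the right side of \eqref{trace} is at least $c_0+\frac{\psi'}{r}(\frac12-Cr)>0$.

\emph{Case 2: $\psi'<C_1$ and $\psi'\le(C_0+1)r$.} The right side of \eqref{trace} is at least $c_0-(C_0+1)(Cr+2\theta)>0$.

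\emph{Case 3: $(C_0+1)r<\psi'<C_1$.} Since $P_\Pi\na v=P_\Pi\na w$, \eqref{angle} gives
\[
\langle\na v,\na r\rangle\ge r-C_0|P_\Pi\na v|,\qquad\text{so}\qquad r\le(C_0+1)|P_{\Theta^\perp}\na v| .
\]
Using \eqref{angle} again, we get
\[
|P_\Theta\na v|=|P_\Theta\na w|\le C_0(C_0+2)\,|P_{\Theta^\perp}\na v| .
\]
By \eqref{tau}, $\tau\ge\tau_0$ for a constant $\tau_0>0$ depending only on $C_0$. The right side of \eqref{trace} is at least $c_0+\frac{\psi'}{r}(\tau_0-Cr-2\theta)>0$.
\end{proof}

\begin{theorem}\label{surround}
Let $K$ be a compact neighborhood of the skeleton $T$, and suppose that some adapted function is strictly $p$-psh on $K$. Then for every open set $U\supset T$ there is an adapted function which is strictly $p$-psh on $K$, negative on $T$, and positive outside $U$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{surround}]
We prove the conclusion with $T_j$ in place of $T$, for all open $U\supset T_j$, by induction on $j$. For $T_0=\emptyset$, add a constant to the given function.

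Let $T_j\subset U$; we may assume $U\subset K$. Take $w$ from the induction hypothesis for the neighborhood $U\setminus\{x_j\}$ of $T_{j-1}$. Scale it so that $w<-3$ on $T_{j-1}$. Then $c=w(x_j)>0$, and $S(x_j)\cap\{w\ge-3\}=T_j\cap\{w\ge-3\}$ is compact.

For small $\delta$, Lemma \ref{close} gives $W\subset U$, closed in $\{-3<w<c+3\delta\}$. We may assume that $(c,c+3\delta]$ contains no critical value of $w$. Lemma \ref{pole} gives $v$ on $\{-2\le w\le c+2\delta\}\setminus W$. We take its tube inside $U$ and away from the other critical points.

By \eqref{chain}, we can choose a nondecreasing function $\kappa$, vanishing exactly on $(-\infty,-1]$, such that $\kappa(v)$ is $p$-psh in $K$. It extends by zero across $W$ and over $\{w\le-2\}$. Let $\chi$ be a cut-off function equal to $1$ on $(-\infty,c+\delta]$ and supported in $(-\infty,c+2\delta)$. Let $\kappa_1$ be smooth and convex, vanishing exactly on $(-\infty,c+\delta/2]$. Put
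\[
V=\chi(w)\kappa(v)+L\,\kappa_1(w).
\]
For large $L$ the last term dominates on $\{c+\delta\le w\le c+2\delta\}$. Hence $V$ is $p$-psh on $K$, and $XV\ge0$ on $N$. Near each critical point $V$ is a smooth nondecreasing function of $w$. Moreover $V$ vanishes on $T_j$, and it is positive outside $U$, where $w>0$ and $v=w$.

Choose $L_1>\max_{T_j}w$ and then $L_2$ large. The $C^3$ function $w-L_1+L_2V$ satisfies all the required inequalities. A $C^2$-small change away from the critical points makes it smooth.
\end{proof}

\section{The deformation theorem}

In this section we pass to families. The metric is allowed to depend on the parameter.

\begin{proposition}\label{deform}
Let $g_\la$ and $f_\la\in\mathcal F_p(N)$, $\la\in\Lambda$, be smooth families of metrics and functions on $N$. Assume that each $f_\la$ has finitely many critical points, and that $f_\la$ is strictly $p$-psh for $g_\la$ when $\la\in\pa\Lambda$. Then there are continuous families of embeddings $e_{\la,s}:N\to N$ and functions $f_{\la,s}\in\mathcal F_p(N)$, $s\in[0,1]$, such that:\\
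(i) $e_{\la,s}=\mathrm{id}$ and $f_{\la,s}=f_\la$ if $s=0$ or $\la\in\pa\Lambda$;\\
(ii) $f_{\la,1}$ is strictly $p$-psh for $e_{\la,1}^*g_\la$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{deform}]
We make three successive deformations.

\emph{Step 1. The critical points.} Let $X=\na f_\la$, and regard $A=D^2f_\la$ as an endomorphism. By compactness, the $p$-th smallest eigenvalue of $A$ is at least some $a_0>0$ at all critical points of the family. Choose a smooth function $\eta\ge0$ which vanishes on $(-\infty,0]$ and is very large on $[a_0,\infty)$. Put $h=\langle\eta(A)X,X\rangle$. Since $A\eta(A)\ge0$, we have $Xh\ge-C|X|^3$.

Let $\chi$ be a cut-off function equal to $1$ near $0$ and supported in $[0,\ve]$, with $|s\chi'(s)|\le\ve$. Let $\beta:\Lambda\to[0,1]$ vanish near $\pa\Lambda$ and equal $1$ whenever $f_\la$ is not strictly $p$-psh on all of $N$. Set
\[
f'_\la=f_\la+\beta(\la)\,\chi(|X|^2)\,h .
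\]
Then $Xf'_\la\ge(1-C\sqrt\ve)|X|^2$ and $|\na f'_\la|\le C|X|$. For small $\ve$, $f'_\la$ is thus an adapted defining function, and the segment from $f_\la$ to $f'_\la$ lies in $\mathcal F_p(N)$. At a critical point its Hessian is $A+2\beta A^2\eta(A)$, and any $p$ eigenvalues of this have positive sum. Replacing $f$ by $f'$, we may assume that every $f_\la$ is strictly $p$-psh at its critical points.

\emph{Step 2. The skeleton.} Fix $\la$. We claim that there is a $C^1$-small function $\phi$, supported away from $\pa N$ and the critical points, such that $f_\la+\phi$ is strictly $p$-psh at every point of the skeleton.

Suppose this has been achieved on $T_{j-1}$. The points of $T_j$ where it fails form a compact subset of $S(x_j)\setminus\{x_j\}$. Let $\zeta\ge0$ equal $1$ on this set and be supported very near it, away from $T_{j-1}$, $\pa N$ and the critical points. By Lemma \ref{stable}, we may assume that $T_j\cap\supp\zeta$ lies in a submanifold $W$ of dimension at most $p-1$, whose squared distance function $r^2$ is $C^3$ near $\supp\zeta$.

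Add $L\zeta r^2\chi_1(r/\rho)$, where $\chi_1$ is a cut-off function equal to $1$ near $0$. Along $W$ this raises $\tr_ED^2$ by at least $2L\zeta$ for every $p$-plane $E$. Its $C^1$ norm is $O(L\rho)$. Take $L$ large and then $\rho$ small, and smooth the result. This proves the claim by induction.

Let $\mathbf T\subset\Lambda\times N$ be the union of all the skeleta. It is compact, because reaching $\pa N$ is an open condition on an orbit. So the same $\phi$ works for nearby parameters, and near $\pa\Lambda$ we may take $\phi=0$. A partition of unity on $\Lambda$ gives defining functions $u_\la$, adapted to $f_\la$, with $u_\la=f_\la$ near $\pa\Lambda$. They are strictly $p$-psh on a compact neighborhood $\mathbf K$ of $\mathbf T\cup(\pa\Lambda\times N)$. We deform $f_\la$ linearly to $u_\la$, keeping the vector field $X=\na f_\la$.

\emph{Step 3. Shrinking.} Write $\mathbf K_\la$ and $\mathbf T_\la$ for the slices, and fix $\la_0$. Choose a compact neighborhood $K$ of $\mathbf K_{\la_0}$ on which $u_{\la_0}$ is strictly $p$-psh. Choose an open set $U\supset\mathbf T_{\la_0}$ with $\{\la_0\}\times\overline U\subset\Int\mathbf K$. Let $w$ be given by Theorem \ref{surround}. For $\la$ near $\la_0$, the function $w$ is strictly $p$-psh on $\mathbf K_\la$ for $g_\la$. It is negative on $\mathbf T_\la$, positive outside $\Int\mathbf K$, and satisfies $Xw>0$ on $\{w\ge0\}$.

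Compose $w$ with a smooth convex function vanishing exactly on $(-\infty,0]$. Patch these functions by a partition of unity on $\Lambda$, and multiply by $1-|\la|^2$. We obtain a family $v_\la\ge0$ which is $p$-psh on $\mathbf K$ and satisfies $Xv_\la\ge0$. It vanishes near $\mathbf T$ and over $\pa\Lambda$, and it is positive outside $\Int\mathbf K$.

The functions $u_\la+sLv_\la$, $s\in[0,1]$, are adapted, and they are negative at their critical points. They are therefore $p$-admissible defining functions of the domains $\{u_\la+sLv_\la\le0\}$. For $s=1$ and large $L$, these domains lie in $\mathbf K$, where the functions are strictly $p$-psh. Remark \ref{isotopy} supplies the embeddings, and we pull the functions back.
\end{proof}

\begin{theorem}\label{soft}
For every $(M,g)$ and every $1\le p\le n-1$, the spaces $\mathcal C_p(M,g)$ and $\mathcal S_p(M)$ are weakly homotopy equivalent over $\mathcal D(M)$. In particular, the weak homotopy type of $\mathcal C_p(M,g)$ is independent of $g$.
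\end{theorem}

\begin{proof}[Proof of Theorem \ref{soft}]
Let $\mathcal P\subset\mathcal S_p(M)$ consist of the pairs with $f$ strictly $p$-psh. The projection $\mathcal P\to\mathcal C_p(M,g)$ has convex fibers and local sections. By partitions of unity it is a weak equivalence.

Given a map $(\Lambda,\pa\Lambda)\to(\mathcal S_p(M),\mathcal P)$, parametrize the domains by a fixed $N$ and pull back $g$. Lemma \ref{generic} and Proposition \ref{deform} deform this map, through maps of pairs, into $\mathcal P$. Hence the inclusion $\mathcal P\subset\mathcal S_p(M)$ is also a weak equivalence.
\end{proof}

\section{Creases and blades}

In this section and the next we change signs. A \emph{height function} is the negative of a defining function. The \emph{index} of a possibly degenerate critical point is the number of negative eigenvalues of the Hessian. Let $\mathcal H_q$ be the space of height functions on $N$ all of whose critical points have index at least $q$. Thus $\mathcal H_0$ is convex, and $\mathcal H_{n-p+1}=-\mathcal F_p(N)$.

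Fix $q\ge0$ and put $m=n-q$. For a family $F=(F_\la)$ of height functions, the \emph{bad set} is the compact set
\[
\Sigma(F)=\{(\la,x): x\text{ is a critical point of }F_\la\text{ of index at most }q\}.
\]
We always assume that it misses $\pa\Lambda\times N$. A \emph{chart} is an open set $V\subset\Int N$ with coordinates $(t,y)\in\R^q\times\R^m$. We write $\pa_t^2F<0$ if this $q\times q$ matrix is negative definite; the condition is vacuous for $q=0$.

\begin{definition}
A \emph{piece} is a compact, relatively open subset of $\Sigma(F)$ which lies in $\Lambda\times V$ for some chart $V$, and on which $\pa_t^2F<0$. A \emph{wall} is a compact set $Y\subset\Lambda\times V$ such that $\pa_t^2F<0$ on $Y$, and $Y\subset\{\ell=0\}$ for a smooth function $\ell(\la,y)$ with $\pa_y\ell\ne0$.
\end{definition}

A concave crease removes the bad set from a wall.

\begin{lemma}\label{crease}
Let $Y_1,\dots,Y_l$ be walls, possibly in different charts, and let $\ve>0$. There is a family $F'$, equal to $F$ outside an arbitrarily small neighborhood of $\Sigma(F)\cap\bigcup Y_i$, such that
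\[
|F'-F|+|d(F'-F)|\le\ve,\qquad D^2F'\le D^2F+\ve g .
\]
Its bad set lies in the $\ve$-neighborhood of $\Sigma(F)$ and misses every $Y_i$. Here $g$ is any fixed metric.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{crease}]
Take cut-off functions $\chi_i$ equal to $1$ near $\Sigma(F)\cap Y_i$, and set
\[
F'=F-s\sum_i\chi_i\sqrt{\ell_i^2+s^4}.
\]
The $C^1$ norm of $F'-F$ is $O(s)$, and $D^2F'\le D^2F+Csg$. So, as $s\to0$, every limit of bad points of $F'$ lies in $\Sigma(F)$. At points of $Y_i$ near $\Sigma(F)$ we also have
\[
D^2F'\le D^2F+Csg-s^{-1}d\ell_i\otimes d\ell_i .
\]
For small $s$, the right side is negative definite on the span of the $t$-directions and one direction transverse to $\ker d\ell_i$. Such points are therefore not bad.
\end{proof}

\begin{corollary}\label{pieces}
A family in $\mathcal H_q$ can be changed, away from $\pa\Lambda$, so that its bad set is a finite disjoint union of pieces.
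\end{corollary}

\begin{proof}[Proof of Corollary \ref{pieces}]
A bad point $(\la_0,x_0)$ has index exactly $q$. So there is a chart centered at $x_0$ with $\pa_t^2F<0$ at that point. Choose a small $\tau>0$. Then choose a small simplex $\Delta$ around $(\la_0,0)$ in $(\la,y)$-space, each of whose facets has an equation with $\pa_y\ell\ne0$. We can arrange that $\pa_t^2F<0$ on $C=\{|t|\le\tau\}\times\Delta$, and that $\pa_tF\ne0$ on $\{|t|=\tau\}\times\Delta$.

Cover $\Sigma(F)$ by the interiors of finitely many such sets $C_i$, and apply Lemma \ref{crease} to their lateral faces. The new bad set is covered by the $C_i$ and misses their boundaries. We still have $\pa_t^2F'<0$ on $C_i$. The intersections of the new bad set with the sets $C_i\setminus\bigcup_{h<i}C_h$ are pieces.
\end{proof}

The connectivity of $(N,\pa N)$ enters through the next lemma. Let $P=B^q\times[0,6]$, with coordinates $(\xi,\sigma)$. Functions on $N$ are pulled back to $P$ without change of notation.

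\begin{lemma}\label{blade}
Assume that $n\ge2q+3$ and that $(N,\pa N)$ is $q$-connected. Let $F\in\mathcal H_q$ have finitely many critical points. Let $x=(t_x,y_x)$ be one of them, in a chart with $\pa_t^2F(x)<0$. There is an embedding $e:P\to N$, with $e^{-1}(\pa N)=\{\sigma=0\}$, such that:\\
(a) $\pa_\sigma F>0$ wherever $\sigma=0$ or $|\xi|=1$;\\
(b) for $\sigma\ge2$ we have
\begin{equation}\label{product}
e(\xi,\sigma)=\big(t_x+\varrho\,\xi/\sigma,\ y_x+(\sigma-4)v\big)
\end{equation}
with constants $\varrho>0$ and $v\in\R^m\setminus\{0\}$; in this region $\pa_\xi^2F<0$, and $\xi\cdot\pa_\xi F<0$ when $|\xi|\ge1/2$;\\
(c) the only critical point in $e(P)$ is $x=e(0,4)$.
\end{lemma}

We call $e$ a \emph{blade} with tip $x$.

\begin{proof}[Proof of Lemma \ref{blade}]
Choose $\varrho$ so that $\pa_t^2F<0$ on $\{|t-t_x|\le\varrho,\ y=y_x\}$. On this disc $(t-t_x)\cdot\pa_tF<0$ for $t\ne t_x$. For small $v$, the map \eqref{product} then satisfies the inequalities in (a) and (b), and also (c), on $B^q\times[1,6]$.

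Apply Lemma \ref{stable}(i) to $-F$. The points whose downward gradient orbit never reaches $\pa N$ lie in countably many submanifolds of dimension at most $n-q$. By Sard's theorem, a generic small translate of the $(q-1)$-sphere $e(\pa B^q\times\{1\})$ misses them. Perturb $e$ accordingly on $\pa B^q\times[1,2)$, continue it down to $\pa N$ along gradient orbits, and smooth the corner. This defines $e$ on $\pa B^q\times[0,6]$ with $\pa_\sigma F>0$. For $q=0$ this part is empty.

The restriction of $e$ to $(B^q\times\{2\})\cup(\pa B^q\times[0,2])$ is a $q$-disc with boundary in $\pa N$. Since $(N,\pa N)$ is $q$-connected, it extends over $B^q\times[0,2]$ with $B^q\times\{0\}$ mapped to $\pa N$. Smooth this map and push $\{0<\sigma<2\}$ slightly inward, so that (a) holds and only $\{\sigma=0\}$ meets $\pa N$. Since $2\dim P<n$, a generic small perturbation on $\{\sigma<2\}$ gives an embedding satisfying (c).
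\end{proof}

\section{A Smale type trading theorem}

Cutting $N$ open along a blade does not change its diffeomorphism type. We shall cut along many disjoint blades, each independent of $\la$, to depths which depend on $\la$. Before cutting, we move the bad points to the tips.

\begin{proposition}\label{remove}
Assume that $n\ge2q+3$ and that $(N,\pa N)$ is $q$-connected. Let $F$ be a family in $\mathcal H_q$ whose members each have finitely many critical points. Let $\Sigma'$ be a piece of $\Sigma(F)$, and put $\Sigma''=\Sigma(F)\setminus\Sigma'$. There is a family of height functions $F^*$, equal to $F$ over $\pa\Lambda$ and near $\Sigma''$, with $\Sigma(F^*)=\Sigma''$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{remove}]
Let $V$ be the chart of $\Sigma'$, and put $P_0=\{|\xi|<1/2,\ \sigma>3\}\subset P$. There are five steps.

\emph{Step 1. A finite cover.} Let $\la_0$ lie in the projection of $\Sigma'$ to $\Lambda$. For each of the finitely many points $x$ of $\Sigma'$ over $\la_0$, take a blade $e_x$ for $F_{\la_0}$, with constant $\varrho_x$. We take these blades disjoint, by making $\varrho_x$ and $v$ small and using general position.

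Choose disjoint compact neighborhoods $G'_x$ of the sets $e_x(P)$, each containing no critical point but $x$. Choose compact neighborhoods $G_x$ of the sets $e_x(P\setminus P_0)$ containing no critical point. By openness, there are numbers $\ve_x>0$ and a compact neighborhood $Q\subset\Int\Lambda$ of $\la_0$ with the following properties.
\begin{itemize}
\item[(1)] $Q\times G_x$ contains no critical point, and $Q\times G'_x$ misses $\Sigma''$.
\item[(2)] Whenever $|a-y_x|<2\ve_x$, some perturbation of $e_x$ satisfies (a) and (b) for all $\la\in Q$, with $a$ in place of $y_x$. It maps $P$ into $\Int G'_x$ and $P\setminus P_0$ into $\Int G_x$.
\item[(3)] Over $Q$, the set $\Sigma'$ lies in the union of the open sets
\[
O_x=\{|t-t_x|<\varrho_x/12,\ |y-y_x|<\ve_x\}.
\]
\end{itemize}
We arrange (1) and (2) first, and then shrink $Q$ to get (3).

Choose finitely many such sets $Q_1,\dots,Q_J$ whose interiors cover the projection of $\Sigma'$. Let $I_j$ index the points $x$ attached to $Q_j$, together with their data. Take smooth functions $\theta_j\ge0$ supported in $\Int Q_j$, with $\sum\theta_j\le1$ and with equality near the projection of $\Sigma'$.

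Fix an open set $\mathcal W$ with $\Sigma'\subset\mathcal W\Subset\Int\Lambda\times V$ such that:
\begin{itemize}
\item[(4)] on $\overline{\mathcal W}$ we have $\pa_t^2F<0$ and $\sum\theta_j=1$;
\item[(5)] $\overline{\mathcal W}$ misses $\Sigma''$ and all the sets $Q_j\times G_x$, $x\in I_j$;
\item[(6)] over $Q_j$, the set $\mathcal W$ lies in $\bigcup_{x\in I_j}O_x$.
\end{itemize}
Fix also a cut-off function $\chi:\Lambda\times N\to[0,1]$, supported in $\mathcal W$ and equal to $1$ near $\Sigma'$.

\emph{Step 2. Disjoint blades.} Let $\delta>0$ be small, depending only on the choices made so far. For each cube $\square=\delta(\mathbf n+[0,1]^m)$, $\mathbf n\in\Z^m$, and each $j$, put
\[
a_{\square,j}=\delta\Big(\mathbf n+\Big(\frac{j}{J+1},\frac12,\dots,\frac12\Big)\Big).
\]
Consider the finitely many triples $i=(j,x,\square)$ with $x\in I_j$ and $\square\subset\{|y-y_x|<2\ve_x\}$. For each of them, take a blade $e_i$ from (2) with $a=a_{\square,j}$.

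We can make all these blades disjoint. Two blades with the same $j$ and $\square$ lie in disjoint sets $G'_x$. For any other pair, the parts $\{\sigma\ge2\}$ lie over segments of $\R^m$ with different midpoints. As $m\ge3$, small changes of the vectors $v$ make these segments disjoint. As $2(q+1)<n$, small perturbations on $\{\sigma<2\}$ then remove all remaining intersections. The properties in (2) are preserved.

Extend each $e_i$ to an embedding of $P\times\{|z|\le\rho\}$, $z\in\R^{m-1}$, meeting $\pa N$ exactly in $\{\sigma=0\}$. For $\sigma\ge2$, let $z$ act by translation of $y$ in $v^\perp$. For small $\rho$ the images are disjoint, and the inclusions in (2) persist. Where $\sigma\ge2$, the coordinate $\xi$ parametrizes the planes $\{y=\mathrm{const}\}$ affinely.

\emph{Step 3. Raising the function along the blades.} Fix a blade $i=(j,x,\square)$. By (a), there are $r_0\in(1/2,1)$ and $\sigma_0\in(0,1)$ such that, for $\la\in Q_j$, we have $\pa_\sigma F>0$ on $P$ whenever $|\xi|\ge r_0$ or $\sigma\le\sigma_0$. Fix $r_1\in(r_0,1)$. Choose smooth functions with values in $[0,1]$ as follows:
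\begin{itemize}
\item $b(\xi)$ is radially nonincreasing, equals $1-|\xi|^2$ for $|\xi|\le r_0$, and is supported in $\{|\xi|<r_1\}$;
\item $\alpha(\sigma)$ is supported in $(0,3)$, nondecreasing on $[0,\sigma_0]$, and equal to $1$ on $[\sigma_0,2]$;
\item $\beta_j(\la)$ is supported in $Q_j$ and equals $1$ near $\supp\theta_j$;
\item $\zeta(s)=e^{-s/(1-s)}$ for $0\le s<1$ and $\zeta(s)=0$ for $s\ge1$, so that $\zeta'\le-\zeta$.
\end{itemize}
Put $A=K\beta_j\alpha b$, with $K$ a large constant, and add $A\,\zeta(|z|^2/\rho^2)$ to $F$. Doing this for every blade gives a family $F^1$. The added term is supported in $Q_j\times G_x$. Hence $F^1=F$ on $\mathcal W$ and near $\Sigma''$.

For small $\rho$, no bad point is created. To see this, consider the $z$-directions orthogonal to the vector $z$. They span a space of dimension at least $m-2\ge q+1$, on which the coordinate Hessian of $F^1$ is $\pa_z^2F+2\rho^{-2}A\zeta'\,\mathrm{Id}$. At a bad point we must therefore have
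\[
A\zeta\le A|\zeta'|\le C\rho^2 .
\]
Since $A\ge0$ is smooth with compact support, $|dA|^2\le CA$. It follows that $|d(A\zeta)|\le C\rho$, and so $|dF|\le C\rho$ at that point. On $Q_j\times G_x$ this contradicts (1). Thus $\Sigma(F^1)=\Sigma(F)$.

We claim that when $\beta_j(\la)=1$, the function $H=F^1_\la$ has the following property at each point of $P\times\{0\}$:
\begin{equation}\label{safe}
\pa_\sigma H\le0\quad\Longrightarrow\quad|\xi|<r_1\ \text{ and }\ \big(\pa_\xi H\ne0\ \text{ or }\ \pa_\xi^2H<0\big).
\end{equation}
If $|\xi|\ge r_1$, or $\sigma\le\sigma_0$, or both $\sigma\le2$ and $|\xi|\ge r_0$, then $\pa_\sigma H>0$. If $\sigma_0\le\sigma\le2$ and $|\xi|\le r_0$, then $\pa_\xi^2H<0$ because $K$ is large. If $\sigma\ge2$, then (b) and the choice of $b$ give $\pa_\xi^2H<0$ for $|\xi|\le1/2$, and $\xi\cdot\pa_\xi H<0$ otherwise. This proves the claim.

Property \eqref{safe} is open. So, when $\beta_j=1$, it holds on a thinner box $Z_i=P\times\{|z|\le\rho'\}\subset N$.

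Choose a smooth $\kappa(\xi)\ge0$ which vanishes for $|\xi|\le r_1$ and equals $6$ for $|\xi|=1$. Choose a smooth $s_j:\Lambda\to[-1,5]$ equal to $5$ on $\supp\theta_j$ and to $-1$ outside $\{\beta_j=1\}$. On $\Lambda\times Z_i$ define
\[
h_i=\sigma+\kappa(\xi)+6|z|^2/\rho'^2-s_j(\la).
\]
The set $\{h_i\le0\}$ is what we shall cut away. We have $h_i\ge1$ on the frontier of $Z_i$ in $N$, and also whenever $\beta_j(\la)\ne1$. By \eqref{product} there is $\ve_0>0$ such that, for all $i=(j,x,\square)$,
\begin{equation}\label{tip}
\theta_j(\la)>0,\ \ |t-t_x|\le\varrho_x/12,\ \ |y-a_{\square,j}|\le\ve_0\quad\Longrightarrow\quad(t,y)\in Z_i,\ \ h_i<0 .
\end{equation}

\emph{Step 4. Moving the bad points to the tips.} Put $\omega_0=0$ and $\omega_j=\theta_1+\dots+\theta_j$. The hypersurfaces
\[
y_l\in\delta\Z\quad(1\le l\le m),\qquad y_1\in\delta\big(\Z+\omega_j(\la)\big)\quad(1\le j\le J)
\]
meet $\overline{\mathcal W}$ in finitely many walls. Apply Lemma \ref{crease} to $F^1$ and these walls, with $\ve=\delta$ and with support in $\mathcal W$. We get a family $F^2$ with bad set $\Sigma''\cup\Sigma^2$, where $\Sigma^2$ lies within $\delta$ of $\Sigma'$ and misses the walls.

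By compactness there is $d_0>0$ with the following property. At each point of $\Sigma^2$, the fractional parts of all the numbers $y_l/\delta$ lie in $[d_0,1-d_0]$, and that of $y_1/\delta$ lies in one of the intervals
\[
[\omega_{j-1}(\la)+d_0,\ \omega_j(\la)-d_0].
\]
These intervals are disjoint and ordered, and the $j$-th is empty unless $\theta_j(\la)>0$.

Choose increasing diffeomorphisms $\phi_{1,\la}$ of $[0,1]$, equal to the identity near the endpoints, which carry the $j$-th interval into a small prescribed open interval around $j/(J+1)$. They exist locally in $\la$, and the requirements are convex. A partition of unity therefore gives a smooth family. For $l\ge2$, choose such a diffeomorphism $\phi_l$ carrying $[d_0,1-d_0]$ close to $1/2$.

Rescale these maps by $\delta$, repeat them on each interval of the grid, and call their inverses $\psi_l:\R\to\R$. Let $\Phi_l$ be the map which changes only $y_l$, by
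\[
y_l\longmapsto y_l+\chi_l\cdot(\psi_l(y_l)-y_l).
\]
Here $\chi_l$ is $\chi$ with its argument $y_l$ replaced by $\delta\lfloor y_l/\delta\rfloor$. This map is smooth, since $\psi_l$ is the identity near $\delta\Z$. It is a diffeomorphism, since on each grid interval it is a convex combination of two increasing diffeomorphisms.

Put $\Phi=\Phi_m\circ\dots\circ\Phi_1$ and $F^3=F^2\circ\Phi$. The map $\Phi$ preserves $\la$, $t$ and every cube $\square$. For small $\delta$ it is supported in $\mathcal W$, and it acts as $(\psi_1,\dots,\psi_m)$ on each set $\{\la\}\times\{t\}\times\square$ that meets $\Sigma^2$.

The bad set of $F^3$ is $\Sigma''\cup\Phi^{-1}(\Sigma^2)$. By construction, each point $(\la,t,y)\in\Phi^{-1}(\Sigma^2)$ has $y\in\square$ and $|y-a_{\square,j}|\le\ve_0$, for some $\square$ and some $j$ with $\theta_j(\la)>0$. By (6), $(t,y)\in O_x$ for some $x\in I_j$. As $\delta$ is small, $(j,x,\square)$ is one of our triples. So \eqref{tip} gives
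\begin{equation}\label{swallow}
\Sigma(F^3)\setminus\Sigma''\subset\bigcup_i\{h_i<0\}.
\end{equation}
The boxes are disjoint, so together with (1) this shows that $\Sigma(F^3)$ misses every set $\{h_i=0\}$.

We must check that $F^3$ still satisfies \eqref{safe}. In the composition $\Phi$, each $\psi_l$ is evaluated at the original coordinate $y_l$, and $|\psi_l(y_l)-y_l|\le\delta$. Hence the first and second $t$-derivatives of the $y$-components of $\Phi$ are $O(\delta)$, with constants depending only on $\chi$. On $\mathcal W$ we have $|dF^2|\le|dF|+\delta$ and $D^2F^2\le D^2F+\delta g$. The chain rule and (4) now give
\[
\pa_t^2F^3\le(\pa_t^2F)\circ\Phi+C\delta\,\mathrm{Id}<0\quad\text{on }\mathcal W,
\]
where $C$ depends only on the data of Step 1. By (5), a point of $\mathcal W\cap(Q_j\times Z_i)$ has $(\xi,\sigma)\in P_0$. At such a point $|\xi|<r_1$ and $\pa_\xi^2F^3<0$. Near every other point of $Q_j\times Z_i$ we have $F^3=F^1$. So \eqref{safe} holds for $H=F^3_\la$ on $Z_i$ whenever $\beta_j(\la)=1$.

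\emph{Step 5. Cutting.} Choose a smooth function $\mu$ vanishing on $(-\infty,0]$, with $\mu''\ge\mu'\ge\mu\ge0$ and $\mu(1)>\max F^3$. For large $L$ and $\tau\in[0,1]$, put
\[
H^\tau=F^3-\tau\mu(1-Lh_i)\ \text{ on }Z_i,\qquad H^\tau=F^3\ \text{ outside the boxes}.
\]
This is a smooth family. At a critical point of $H^\tau$ in $Z_i$, put $\nu=\tau L\mu'(1-Lh_i)\ge0$. Then
\begin{equation}\label{crit}
dF^3=-\nu\,dh_i,\qquad\text{and in particular}\qquad\nu=-\pa_\sigma F^3 .
\end{equation}
So $\nu$ is bounded independently of $L$. The point also stays a fixed distance from $\pa N$, where $\pa_\sigma F^3>0$. Hence $H^\tau\ge F^3-\nu/L>0$ at this point, and $0$ is a regular value of every $H^\tau_\la$.

Remark \ref{isotopy} gives diffeomorphisms from $N$ onto $N_\la=\{H^1_\la\ge0\}$, equal to the identity over $\pa\Lambda$ and near $\Sigma''$. Let $F^*$ be the pullback of $H^1$.

It remains to find the bad points of $H^1$ in the domains $N_\la$. These domains miss the sets $\{h_i\le0\}$. By \eqref{swallow}, a bad point outside $\Sigma''$ must satisfy $0<h_i<1/L$ for some $i$. At such a point
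\begin{equation}\label{hess}
D^2H^1=D^2F^3+\nu D^2h_i-L^2\mu''\,dh_i\otimes dh_i,\qquad L^2\mu''\ge L\nu .
\end{equation}
Suppose that such points exist for a sequence $L\to\infty$. Passing to a subsequence, they converge to a point of $\{h_i=0\}$, and $\nu\to\nu_\infty$.

If $\nu_\infty=0$, the limit is a critical point of $F^3$. It is not bad, so its index is at least $q+1$. By \eqref{hess}, the same holds for $H^1$ at the approximating points, a contradiction.

If $\nu_\infty>0$, then $\pa_\sigma F^3<0$ at the limit. By \eqref{safe}, $|\xi|<r_1$ there, so $h_i$ is independent of $\xi$ nearby. Now \eqref{crit} gives $\pa_\xi F^3=0$ at the limit, and \eqref{safe} gives $\pa_\xi^2F^3<0$. Since $L\nu\to\infty$, the form \eqref{hess} is eventually negative definite on the $q+1$ directions $(\xi,\sigma)$. This is again a contradiction.

Thus $\Sigma(F^*)=\Sigma''$ for large $L$.
\end{proof}

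\begin{theorem}\label{trade}
Let $2p\ge n+3$. The space $\mathcal F_p(N)$ is weakly contractible if $(N,\pa N)$ is $(n-p)$-connected, and it is empty otherwise.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{trade}]
If $\mathcal H_{n-p+1}$ is nonempty, it contains a Morse function. Then $N$ is built from a collar of $\pa N$ with handles of index greater than $n-p$, so the pair is $(n-p)$-connected.

Conversely, assume this connectivity, and take a family $\pa\Lambda\to\mathcal H_{n-p+1}$. By convexity it extends to a family $\Lambda\to\mathcal H_0$. Suppose that it extends to $\Lambda\to\mathcal H_q$ for some $q\le n-p$. Note that $n\ge2q+3$.

By Corollary \ref{pieces}, we may assume that the bad set is a disjoint union of $l$ pieces, some possibly empty. This property implies that the family lies in $\mathcal H_q$. It survives $C^2$-small perturbations, which also preserve the homotopy class of the boundary family in $\mathcal H_{n-p+1}$. We may therefore apply Lemma \ref{generic} and then Proposition \ref{remove}, lowering $l$ by one.

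After $l$ such steps the family lies in $\mathcal H_{q+1}$. Induction on $q$ gives an extension in $\mathcal H_{n-p+1}$. The case $k=0$ shows that this space is nonempty.
\end{proof}

\section{Geometric applications}

In this section we combine the two halves. Let $\mathcal D_q(M)$ be the union of the components of $\mathcal D(M)$ on which $(\Omega,\pa\Omega)$ is $q$-connected.

\begin{theorem}\label{main}
Let $(M,g)$ be any Riemannian $n$-manifold, and let $(n+3)/2\le p\le n-1$. Then the inclusion
\[
\mathcal C_p(M,g)\hookrightarrow\mathcal D_{n-p}(M)
\]
is a weak homotopy equivalence.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
The projection $\mathcal S_p(M)\to\mathcal D(M)$ is locally trivial, with fiber $\mathcal F_p(\Omega)$ over $\Omega$. By Theorem \ref{trade}, it is a weak equivalence onto $\mathcal D_{n-p}(M)$. Now apply Theorem \ref{soft}.
\end{proof}

By Lemma \ref{wu}, the case $p=n-1$ gives the parametric form of the theorem of Lawson and Michelsohn.

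\begin{corollary}\label{mean}
Let $n\ge5$, and let $(M,g)$ have nonnegative Ricci curvature. The inclusion of the space of domains with mean convex boundary into $\mathcal D_1(M)$ is a weak homotopy equivalence. In particular, if two closed connected embedded mean convex hypersurfaces of $\R^n$ are isotopic, then they are isotopic through mean convex hypersurfaces.
\end{corollary}

Here hypersurfaces of $\R^n$ are regarded as boundaries of the domains they enclose. The next corollary shows that there is no Smale type contractibility theorem for mean convex spheres in high dimensions.

\begin{corollary}\label{spheres}
Let $n\ge6$ and $(n+3)/2\le p\le n-1$. The space of strictly $p$-convex embedded $(n-1)$-spheres in $\R^n$ is weakly equivalent to the space of all embedded $(n-1)$-spheres. It is simply connected. For each $j\ge1$, it has $\pi_{4j}\otimes\mathbb Q\cong\mathbb Q$ once $n$ is sufficiently large.
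\end{corollary}

\begin{proof}[Proof of Corollary \ref{spheres}]
Every such sphere bounds a smooth ball (\cite{M}). So Lemma \ref{wu} and Theorem \ref{main} identify our space with $\Emb(B^n,\R^n)/\Diff(B^n)$. We have $\Emb(B^n,\R^n)\simeq O(n)$ and $\Diff(B^n)\simeq O(n)\times C(B^{n-1})$, where $C$ denotes the pseudoisotopy space. Hence the quotient is connected, and its $\pi_{i+1}$ is $\pi_iC(B^{n-1})$.

By Cerf's theorem (\cite{C}), $\pi_0C(B^{n-1})=0$ for $n\ge6$. For $n$ large in terms of $j$, it is known that $\pi_{4j-1}C(B^{n-1})\otimes\mathbb Q\cong K_{4j+1}(\Z)\otimes\mathbb Q\cong\mathbb Q$. This rests on work of Waldhausen and Borel; see \cite{FH} and \cite{I}.
\end{proof}

Finally we let the metric vary.

\begin{theorem}\label{metrics}
Let $N$ be a compact connected $n$-manifold with nonempty boundary.\\
(i) Let $(n+3)/2\le p\le n-1$. The space of metrics on $N$ with positive sectional curvature and strictly $p$-convex boundary is weakly contractible if $(N,\pa N)$ is $(n-p)$-connected, and empty otherwise.\\
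(ii) Let $n\ge5$. The space of metrics on $N$ with positive Ricci curvature and mean convex boundary is weakly contractible if $(N,\pa N)$ is $1$-connected, and empty otherwise.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{metrics}]
In case (ii), put $p=n-1$. Emptiness follows from Lemma \ref{wu} and Theorem \ref{trade}. Assume now the stated connectivity.

Let $\mathcal R$ be the space of metrics with the given curvature condition and no boundary condition. Gromov's theorem (\cite{G}) states that an open, diffeomorphism-invariant differential relation on $N$ satisfies the parametric $h$-principle, since $N$ has no closed component. Over each $1$-jet of a metric, the $2$-jets with positive sectional (or Ricci) curvature form a nonempty open convex set. So the space of formal solutions, and hence $\mathcal R$, is weakly contractible.

Let $g_\la$, $\la\in\pa\Lambda$, be a family in $\mathcal R$ with strictly $p$-convex boundary. Extend it over $\Lambda$ in $\mathcal R$. Lemma \ref{wu} and a partition of unity give strictly $p$-psh defining functions $f_\la$ over $\pa\Lambda$. By Theorem \ref{trade}, they extend over $\Lambda$ in $\mathcal F_p(N)$.

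Apply Lemma \ref{generic} and Proposition \ref{deform}. The metrics $e_{\la,1}^*g_\la$ lie in $\mathcal R$, have strictly $p$-convex boundary, and agree with $g_\la$ over $\pa\Lambda$. As $k\ge0$ is arbitrary, the theorem follows.
\end{proof}

\begin{remark}
(i) The existence and nonexistence statements in Theorem \ref{metrics} go back to \cite{LM}, \cite{Sh1}, \cite{Sh2} and \cite{W}. The new assertion is contractibility.\\
(ii) Theorem \ref{main} needs some restriction on $p$. For $p=1$, the strictly convex domains of $\R^n$ form a contractible space, while by Corollary \ref{spheres} the space of all balls is not contractible for large $n$.\\
(iii) We do not claim that the range $2p\ge n+3$ is optimal. Outside it, and in particular for mean convex domains in dimensions three and four, we obtain only the reduction given by Theorem \ref{soft}.
\end{remark}

\addcontentsline{toc}{section}{References}
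\begin{thebibliography}{BHH2}

\bibitem[AMW]{AMW} A. Ach\'e, D. Maximo and H. Wu, Metrics with non-negative Ricci curvature on convex three-manifolds, Geom. Topol. 20 (2016); arXiv:1505.06789.

\bibitem[BHH1]{BHH1} R. Buzano, R. Haslhofer and O. Hershkovits, The moduli space of two-convex embedded spheres, J. Differential Geom. 118 (2021); arXiv:1607.05604.

\bibitem[BHH2]{BHH2} R. Buzano, R. Haslhofer and O. Hershkovits, The moduli space of two-convex embedded tori, Int. Math. Res. Not. (2019); arXiv:1703.01758.

\bibitem[BM]{BM} R. Buzano and S. Maillot, Mean curvature flow and Heegaard surfaces in lens spaces, arXiv:2312.07232.

\bibitem[C]{C} J. Cerf, La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie, Publ. Math. IH\'ES 39 (1970), 5--173.

\bibitem[CE]{CE} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc., 2012.

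\bibitem[FH]{FH} F. T. Farrell and W. C. Hsiang, On the rational homotopy groups of the diffeomorphism groups of discs, spheres and aspherical manifolds, Proc. Sympos. Pure Math. 32, Part 1 (1978), 325--337.

\bibitem[G]{G} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[GRW]{GRW} S. Galatius and O. Randal-Williams, Stable moduli spaces of high-dimensional manifolds, Acta Math. 212 (2014), 257--377.

\bibitem[H]{H} A. Hatcher, Higher simple homotopy theory, Ann. of Math. 102 (1975), 101--137.

\bibitem[HL]{HL} F. R. Harvey and H. B. Lawson, $p$-convexity, $p$-plurisubharmonicity and the Levi problem, Indiana Univ. Math. J. 62 (2013), 149--169.

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[HW]{HW} A. Hatcher and J. Wagoner, \emph{Pseudo-isotopies of compact manifolds}, Ast\'erisque 6, 1973.

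\bibitem[I]{I} K. Igusa, The stability theorem for smooth pseudoisotopies, $K$-Theory 2 (1988), 1--355.

\bibitem[JLY]{JLY} Q. Ji, X. Liu and G. Yu, $L^2$-estimates on $p$-convex Riemannian manifolds, Adv. Math. 253 (2014), 234--280.

\bibitem[K]{K} A. Kelley, The stable, center-stable, center, center-unstable, unstable manifolds, J. Differential Equations 3 (1967), 546--570.

\bibitem[LM]{LM} H. B. Lawson and M.-L. Michelsohn, Embedding and surrounding with positive mean curvature, Invent. Math. 77 (1984), 399--419.

\bibitem[M]{M} J. Milnor, \emph{Lectures on the $h$-cobordism theorem}, Princeton Univ. Press, 1965.

\bibitem[Sh1]{Sh1} J.-P. Sha, $p$-convex Riemannian manifolds, Invent. Math. 83 (1986), 437--447.

\bibitem[Sh2]{Sh2} J.-P. Sha, Handlebodies and $p$-convexity, J. Differential Geom. 25 (1987), 353--361.

\bibitem[T]{T} J.-C. Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.

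\bibitem[Th]{Th} W. Thurston, The theory of foliations of codimension greater than one, Comment. Math. Helv. 49 (1974), 214--231.

\bibitem[W]{W} H. Wu, Manifolds of partially positive curvature, Indiana Univ. Math. J. 36 (1987), 525--548.

\end{thebibliography}
\end{document}
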